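\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\Abb}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
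\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inter}{int}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title[Optimal higher integrability in convex cones]{Optimal higher integrability for cone-valued\\ measures satisfying a PDE constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\A$ be a homogeneous constant-coefficient operator of any order $k$ on $\R^d$, and let $\K$ be any closed convex cone that meets its wave cone only at the origin. We prove that $\K$-valued measures obey the elliptic estimate
\[
\|\mu\|_{L^p(\Omega')}\lesssim|\mu|(\Omega)+\|\A\mu\|_{W^{-k,p}(\Omega)},\qquad\Omega'\Subset\Omega,
\]
exactly for $p$ in a non-empty interval $(1,q_*)$. For constant-rank operators we characterize the optimal exponent and prove the conjecture of Guerra, Rai\c t\u a and Schrecker on the maximal gain of integrability, endpoint included. Without constant rank that conjecture is false. When $d/(d-k)<q_*$, we also give a necessary and sufficient condition for the limiting estimate with measure data.

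\smallskip
\noindent\textsc{Keywords:} $\A$-free measure, wave cone, compensated integrability, quasiconcavity.
\end{abstract}

\maketitle

\section{Introduction}

Consider a differential operator of order $k\ge1$ on $\R^d$,
\[
\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,\qquad A_\alpha\in\mathrm{Lin}(V,W),
\]
where $V$ and $W$ are real inner product spaces of finite dimension. Its symbol and its wave cone are
\[
\Abb(\xi):=\sum_{|\alpha|=k}A_\alpha\xi^\alpha,\qquad\Lambda_\A:=\bigcup_{|\xi|=1}\ker\Abb(\xi).
\]
If $\mu$ and $\sigma=\A\mu$ are measures, the polar of the singular part of $\mu$ lies in $\Lambda_\A$, by a theorem of De~Philippis and Rindler~\cite{DR}. Hence $\mu$ is absolutely continuous if its polar takes values in a closed convex cone $\K$ with
\begin{equation}\label{eq:ell}
\K\cap\Lambda_\A=\{0\}.
\end{equation}
We ask for which $p$ this can be quantified as
\begin{equation}\label{eq:main}
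\|\mu\|_{L^p(\Omega')}\le C\bigl(|\mu|(\Omega)+|\sigma|(\Omega)\bigr),\qquad\Omega'\Subset\Omega.
\end{equation}

Arroyo-Rabasa, De~Philippis, Hirsch, Rindler and Skorobogatova~\cite[Theorem~1.1]{ADHRS} proved~\eqref{eq:main} for $p<d/(d-k)$ when $\K$ is sufficiently close, depending on $p$, to a subspace satisfying~\eqref{eq:ell}. They asked what happens for general cones. Guerra, Rai\c t\u a and Schrecker~\cite{GRS}, extending work of Serre~\cite{Serre}, found the sharp exponents for several special pairs $(\A,\K)$ and showed that they depend on the cone.

For \emph{first-order} operators and cones containing no line, the smallness assumption was recently removed. Gennaioli and Rindler~\cite[Theorem~1.9]{GR} obtained an exponent $p>1$ for $\A$-free measures under the constant-rank condition. De~Philippis, Gennaioli, Pigati and Rindler~\cite[Theorem~1.4]{DGPR} allowed a source $\sigma$ and any first-order operator. Neither result identifies the best exponent. For $k\ge2$, the general equi-integrability criterion of Arroyo-Rabasa and Aussedat~\cite{AA} still requires a small aperture. Here we treat all orders and all cones, and then determine the range of exponents.

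\subsection*{Notation}
The sets $\Omega'\Subset\Omega\subset\R^d$ are open. We write $\M(\Omega;\K)$ for the finite $V$-valued measures whose polar lies in $\K$ almost everywhere. A cone is \emph{pointed} if $\K\cap(-\K)=\{0\}$. The operator $\A$ has \emph{constant rank} if the rank of $\Abb(\xi)$ is the same for all $\xi\ne0$. We let $T$ be the Fourier multiplier with symbol $\Abb(\xi/|\xi|)$ and set $\|\A v\|_{\dot W^{-k,p}}:=\|Tv\|_{L^p}$. The mean of a map $u$ on $\T^d=\R^d/\Z^d$ is $\bar u$. Finally, $p^{*k}:=dp/(d-kp)$ if $kp<d$, and $p^{*k}:=\infty$ otherwise.

\begin{theorem}[Higher integrability]\label{thm:main}
Let $\K\subset V$ be a closed convex cone satisfying~\eqref{eq:ell}. There is an exponent $q_*=q_*(\A,\K)\in(1,\infty]$ such that, for $1<p<\infty$, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $p<q_*$;
\item there is a constant $C$ such that
\begin{equation}\tag{$\mathrm{CZ}_p$}
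\|v\|_{L^p}\le C\|\A v\|_{\dot W^{-k,p}}\qquad\text{for all }v\in C_c^\infty(\R^d;\K);
\end{equation}
\item for all $\Omega'\Subset\Omega$ there is a constant $C$ such that
\[
\|\mu\|_{L^p(\Omega')}\le C\bigl(|\mu|(\Omega)+\|\A\mu\|_{W^{-k,p}(\Omega)}\bigr)\qquad\text{for all }\mu\in\M(\Omega;\K).
\]
\end{enumerate}
In particular, \eqref{eq:main} holds for $1\le p<\min\{q_*,1^{*k}\}$, and for all $1\le p<q_*$ if $\sigma=0$.
\end{theorem}

\begin{remark}
Let $L$ be a subspace satisfying~\eqref{eq:ell}, let $p\ge2$, and suppose $\dist(z,L)\le\eps|z|$ on $\K$. Invert $\Abb(\xi)|_L$ and use that Mihlin multipliers have norm $O(p)$ on $L^p$. This gives $\|v\|_{L^p}\le Cp\,(\|Tv\|_{L^p}+\eps\|v\|_{L^p})$ for $\K$-valued $v$. So $q_*\ge c(\A,L)/\eps$ for small $\eps$, and we recover the perturbative theorem of~\cite{ADHRS}.
\end{remark}

Scaling rules out~\eqref{eq:main} for $p>1^{*k}$ unless $\K=\{0\}$. The limiting case was obtained in~\cite{ADHRS}, again perturbatively, for constant-rank operators that are \emph{canceling} in the sense of Van~Schaftingen~\cite{VS}, meaning that $\bigcap_{|\xi|=1}\im\Abb(\xi)=\{0\}$. The exact condition is the absence of point sources.

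\begin{theorem}[Limiting estimate]\label{thm:limit}
In the setting of Theorem~\ref{thm:main}, let $k<d$ and $d/(d-k)<q_*$. Then~\eqref{eq:main} holds on $\M(\Omega;\K)$ with $p=d/(d-k)$, for all $\Omega'\Subset\Omega$, if and only if, for every ball $B$ centered at $0$ and every $e\in W$,
\begin{equation}\label{eq:NC}
\mu\in\M(B;\K),\quad\A\mu=e\delta_0\qquad\Longrightarrow\qquad e=0.
\end{equation}
This condition holds if $\A$ is canceling and has constant rank. It also holds for every $\A$ of odd order if $\K$ is pointed.
\end{theorem}

We turn to the optimal exponent. Fix a non-empty open convex cone $\U$ with $\U\cap\Lambda_\A=\emptyset$. By a \emph{subcone} we mean a closed convex cone contained in $\U\cup\{0\}$. Subcones are pointed and satisfy~\eqref{eq:ell}.

\begin{conjecture}[{\cite[Conjecture~1.1]{GRS}}]\label{conj}
There is $q_{\max}\in[1,\infty]$ for which the estimate
\begin{equation}\label{eq:GRS}
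\|v\|_{L^q}\le C\|\A v\|_{L^p},\qquad v\in C_c^\infty(B_1;\K),
\end{equation}
holds on every subcone $\K$ if $1\le p<d$, $q\le q_{\max}$ and $q<p^{*k}$, whereas for each $q>q_{\max}$ it fails on some subcone even with $p=\infty$.
\end{conjecture}

We say that a cone $\K$ satisfies $(\mathrm{RH}_q)$ if there is a constant $C$ such that
\begin{equation}\tag{$\mathrm{RH}_q$}
\|u\|_{L^q(\T^d)}\le C|\bar u|\qquad\text{for all }u\in C^\infty(\T^d;\K)\text{ with }\A u=0.
\end{equation}
A continuous function $F$ on $\U$ is \emph{$\A$-quasiconcave} if $\int_{\T^d}F(u)\le F(\bar u)$ for all $u\in C^\infty(\T^d;\U)$ with $\A u=0$.

\begin{theorem}[Optimal exponent]\label{thm:opt}
Let $\A$ have constant rank, and let $q_{\max}$ be the infimum of $q_*(\A,\K)$ over all subcones $\K$ of $\U$. For $1\le q<\infty$ the following are equivalent:
\begin{enumerate}[\upshape(a)]
\item $q\le q_{\max}$;
\item $q<q_*(\A,\K)$ for every subcone $\K$;
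\item \eqref{eq:GRS} holds on every subcone, for all $p\in[1,\infty]$ with $q<p^{*k}$;
\item \eqref{eq:GRS} holds on every subcone for $p=\infty$;
\item every subcone satisfies $(\mathrm{RH}_q)$;
\item there is a positively $q$-homogeneous $\A$-quasiconcave function $F\colon\U\to(0,\infty)$.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds for all constant-rank operators.
\end{theorem}

For constant-rank operators the three theorems together answer our question. The estimate~\eqref{eq:main} holds on all subcones of $\U$, with $1\le p<\infty$, precisely when $p\le q_{\max}$ and either $p<1^{*k}$, or $p=1^{*k}$ and~\eqref{eq:NC} holds on all subcones.

Conjecture~\ref{conj} is false without constant rank (Example~\ref{ex:rank}). In~(f), quasiconcavity cannot be replaced by concavity along $\Lambda_\A$ (Example~\ref{ex:sverak}), although the two give the same exponent in the examples of~\cite{GRS}. We leave two points open. We do not know whether $q_{\max}=1$ can occur, even though $q_*>1$ on each subcone. Also, for operators of non-constant rank we do not determine the optimal range in~\eqref{eq:main}.

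\subsection*{Structure of the paper}
Section~\ref{sec:appl} contains two consequences and Section~\ref{sec:prel} the preliminaries. In Section~\ref{sec:RH} we prove $(\mathrm{RH}_q)$ for some $q>1$. In Section~\ref{sec:trunc} we pass from $(\mathrm{RH}_q)$ to $(\mathrm{CZ}_p)$ by a truncation that respects both the PDE and the cone. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:ex} contains the counterexamples.

\section{Compensated compactness and embeddings}\label{sec:appl}

Theorem~\ref{thm:main} immediately excludes concentrations.

\begin{corollary}
Let $\K$ be as in Theorem~\ref{thm:main}. If $\mu_j\in\M(\Omega;\K)$ and $\sup_j(|\mu_j|(\Omega)+|\A\mu_j|(\Omega))<\infty$, then $(|\mu_j|^p)_j$ is locally equi-integrable for $1\le p<\min\{q_*,1^{*k}\}$.
\end{corollary}

The next statement applies to gradients of $\mathrm{BV}$ maps and to symmetric gradients of $\mathrm{BD}$ maps.

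\begin{corollary}
Let $\mathcal D$ be a homogeneous elliptic operator of order $m$ with values in $V$ and symbol $\mathbb D$. Let $\K$ be a closed convex cone with $\K\cap\im\mathbb D(\xi)=\{0\}$ for all $\xi$. There is $p>1$ such that
\[
\|u\|_{W^{m,p}(\Omega')}\le C\bigl(\|u\|_{L^1(\Omega)}+|\mathcal Du|(\Omega)\bigr)\qquad\text{whenever }\mathcal Du\in\M(\Omega;\K).
\]
\end{corollary}

\begin{proof}
Choose $\A$ with $\ker\Abb(\xi)=\im\mathbb D(\xi)$ for $\xi\neq0$ (Section~\ref{sec:pot}). Apply Theorem~\ref{thm:main} to the $\A$-free measure $\mathcal Du$, and then the interior $L^p$ estimate for $\mathcal D$.
\end{proof}

\section{Preliminaries}\label{sec:prel}

\subsection{Kernels}
We use standard harmonic analysis as in~\cite{Stein70,Stein93}. We write $m(D)$ for the Fourier multiplier with symbol $m$, and $M$ for the centered maximal operator. Symbols that are $0$-homogeneous and smooth off the origin give bounded operators on $L^p$, $1<p<\infty$. For $n>0$, a dyadic decomposition shows that
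\begin{equation}\label{eq:decay}
|\partial^\alpha m(\xi)|\le C_\alpha|\xi|^{n-|\alpha|}e^{-|\xi|}\ \text{ for all }\alpha\qquad\Longrightarrow\qquad|\check m(x)|\lesssim(1+|x|)^{-d-n}.
\end{equation}
The Poisson kernel $P_t(x)=c_d\,t\,(t^2+|x|^2)^{-(d+1)/2}$ satisfies, for $0<s\le t$,
\begin{equation}\label{eq:harnack}
\frac stP_t\le P_s\le\Bigl(\frac ts\Bigr)^dP_t,\qquad P_t(x+y)\le\Bigl(1+\frac{|y|}t\Bigr)^{d+1}P_t(x).
\end{equation}
These inequalities pass to Poisson extensions of non-negative functions. Moreover, $P_t*|f|\le Mf$.

\subsection{Cones}
Let $\K\ne\{0\}$ be a pointed closed convex cone. We fix a linear form $\ell$ with $|z|\le\ell(z)$ on $\K$, and $e\in\K$ with $\ell(e)=1$. For $0<\theta\le1/(2|\ell|)$ put
\[
\K_\theta:=\{z+h:z\in\K,\ |h|\le\theta\ell(z)\}.
\]
This is the cone over the closed $\theta$-neighborhood of the compact convex set $\K\cap\{\ell=1\}$. It is therefore closed, convex and pointed, and $\K\setminus\{0\}\subset\inter\K_\theta$. If $\K$ satisfies~\eqref{eq:ell}, or is a subcone of $\U$, the same holds for $\K_\theta$ when $\theta$ is small.

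\subsection{Potentials}\label{sec:pot}
We recall a construction of Rai\c t\u a~\cite{Raita}. Let $\A$ have constant rank $r\ge1$, and let $\Pi(\xi)$ be the orthogonal projection onto $\ker\Abb(\xi)$. With $H=\Abb^*\Abb$, write $\det(\lambda-H(\xi))=\lambda^{\dim V-r}g(\lambda,\xi)$. Then $g$ is a polynomial, $g_0(\xi):=g(0,\xi)\ne0$ for $\xi\ne0$, and $g(H(\xi),\xi)=g_0(\xi)\Pi(\xi)$. Thus $g_0\Pi$ is the symbol of a homogeneous operator $\B$ of order $l=2kr$ with $\A\B=0$. Every smooth periodic $\A$-free field is of the form $\bar u+\B\psi$ with $\psi$ smooth and periodic.

Applied to $\Abb^*$, the construction gives an operator whose symbol has kernel $\im\Abb(\xi)$. Since $\mathrm{Id}-\Pi=\Abb^\dagger\Abb$, where the pseudo-inverse $\Abb^\dagger$ is smooth on the sphere, we also have
\begin{equation}\label{eq:proj}
\|v-\Pi(D)v\|_{L^p}\lesssim\|Tv\|_{L^p}.
\end{equation}

\subsection{Localization}
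The first lemma is a standard absorption argument, cf.~\cite{Simon}.

\begin{lemma}\label{lem:abs}
Let $v\in L^p(B_R)$ and $n,E\ge0$. Suppose that for every $\theta>0$ and every ball $B_r(x)\subset B_R$,
\[
\|v\|_{L^p(B_{r/8}(x))}\le\theta\|v\|_{L^p(B_r(x))}+C_\theta r^{-n}E.
\]
Then $\|v\|_{L^p(B_{R/2})}\le CR^{-n}E$, where $C$ depends only on $d$, $n$ and the constants $C_\theta$.
\end{lemma}

\begin{proof}
Let $X<\infty$ be the supremum of $r^n\|v\|_{L^p(B_{r/2}(x))}$ over $B_r(x)\subset B_R$. Cover $B_{r/2}(x)$ by $C_d$ balls $B_{r/32}(y)$ centered in it, and apply the hypothesis on each $B_{r/4}(y)$. Since $B_{r/2}(y)\subset B_R$, we get $X\le C_d(2^n\theta X+4^nC_\theta E)$. Now take $\theta$ small.
\end{proof}

\begin{lemma}\label{lem:loc}
For a closed convex cone $\K$, statements \textup{(ii)} and \textup{(iii)} of Theorem~\ref{thm:main} are equivalent. If they hold and $\K\neq\{0\}$ is pointed, then $\K_\theta$ satisfies $(\mathrm{RH}_p)$ for small $\theta$.
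\end{lemma}

\begin{proof}
Assume (ii). Let $v$ be smooth and $\K$-valued on $\overline{B_2}$, and let $\zeta\in C_c^\infty(B_2;[0,1])$ equal $1$ on $B_1$. Use Young's inequality at low frequencies and Mihlin's theorem at high frequencies. Since the commutator $[\A,\zeta]$ has order $k-1$,
\begin{align*}
\|\zeta v\|_{L^p}\lesssim\|T(\zeta v)\|_{L^p}&\lesssim\|\zeta v\|_{L^1}+\|\A(\zeta v)\|_{W^{-k,p}(\R^d)}\\
&\lesssim\|v\|_{L^1(B_2)}+\|\A v\|_{W^{-k,p}(B_2)}+\|v\|_{W^{-1,p}(B_2)}.
\end{align*}
The embedding $L^p(B_2)\subset W^{-1,p}(B_2)$ is compact, so the last term is at most $\theta\|v\|_{L^p(B_2)}+C_\theta\|v\|_{L^1(B_2)}$. Rescaling, Lemma~\ref{lem:abs} and a covering give (iii) for smooth maps. The case of measures follows by mollification, which preserves the constraint because $\K$ is closed and convex.

Conversely, apply (iii) on $B_1\Subset B_2$ to $v(R\,\cdot)$. This gives
\[
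\|v\|_{L^p(B_R)}\lesssim R^{-d+d/p}\|v\|_{L^1}+\|Tv\|_{L^p},
\]
and (ii) follows as $R\to\infty$.

By cut-off and mollification, $(\mathrm{CZ}_p)$ extends to $L^p(\R^d;\K)$. Applying it to the nearest-point projection of $v$ onto $\K$, we get $\|v\|_{L^p}\lesssim\|Tv\|_{L^p}+\|\dist(v,\K)\|_{L^p}$ for every $v\in L^p(\R^d;V)$. For $\K_\theta$-valued $v$ and small $\theta$ the last term can be absorbed. Thus (ii) and (iii) hold on $\K_\theta$. This implies $(\mathrm{RH}_p)$, since $\|u\|_{L^1(\T^d)}\lesssim|\bar u|$ for fields with values in a pointed closed convex cone.
\end{proof}

\section{A reverse H\"older inequality}\label{sec:RH}

\begin{proposition}\label{prop:RH}
Every pointed closed convex cone $\K$ with~\eqref{eq:ell} satisfies $(\mathrm{RH}_q)$ for some $q>1$.
\end{proposition}

Step~1 below is a Poisson version of the heat-flow energy estimates of~\cite{GR,DGPR}. For $k=1$ the PDE bounds the gradient of the density pointwise in terms of the gradient of the polar. Steps~2 and~3 replace this bound when $k$ is arbitrary.

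\begin{proof}
Assume $\K\ne\{0\}$, and let $u\in C^\infty(\T^d;\K)$ be $\A$-free. After adding a small multiple of $e$ we may assume $\ell(u)>0$. On $\T^d\times[0,\infty)$ define
\[
U(\cdot,t):=P_t*u,\qquad\rho:=\ell(U)>0,\qquad Z:=U/\rho\in\K\cap\{\ell=1\}.
\]
Then $|Z|\le1$, and all derivatives of $U$ decay exponentially in $t$. In this proof $\nabla$ and $\Delta$ act in $(x,t)$. For $1<q\le2$ put
\[
I:=\int_{\T^d}\ell(u)^q\dd x,\qquad X:=\iint t\rho^{q-2}|\nabla\rho|^2\dd x\dd t,\qquad Y:=\iint t\rho^q|\nabla Z|^2\dd x\dd t.
\]
No constant below depends on $q$.

\step{Step 1. Energy estimates.} Green's formula $\iint t\Delta f=\int f(\cdot,0)-f(\infty)$, applied to $\rho^q$, gives
\begin{equation}\label{eq:X}
q(q-1)X=I-\ell(\bar u)^q.
\end{equation}
Since $\rho$ and $\rho Z$ are harmonic, $\rho\Delta Z=-2\nabla\rho\cdot\nabla Z$. Therefore
\begin{align*}
\Delta(\rho^q|Z|^2)&=q(q-1)\rho^{q-2}|\nabla\rho|^2|Z|^2+2(q-1)\rho^{q-1}\nabla\rho\cdot\nabla|Z|^2+2\rho^q|\nabla Z|^2\\
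&\ge\rho^q|\nabla Z|^2-4(q-1)^2\rho^{q-2}|\nabla\rho|^2.
\end{align*}
Green's formula and~\eqref{eq:X} yield
\begin{equation}\label{eq:Y}
Y\le I+4(q-1)^2X\le3I.
\end{equation}

\step{Step 2. Raising the number of derivatives.} Fix $x$ and an integer $j\ge1$. By~\eqref{eq:harnack}, $t/\rho(x,t)$ is non-decreasing in $t$. Hence so is $w(t):=t^{2j-1}\rho(x,t)^{q-2}$, and $\int_0^tw\le tw(t)$. For $h=\nabla\partial_t^{j-1}\rho(x,\cdot)$, integration by parts gives $\int w|h|^2\le2\int tw|h||h'|$. Thus $\int w|h|^2\le4\int t^2w|h'|^2$. Iterating up to $n:=2d+4$, we obtain
\begin{equation}\label{eq:hardy}
X\le4^{n-1}\iint\rho^{q-2}\,|t^n\nabla\partial_t^{n-1}\rho|^2\,\frac{\dd x\dd t}t.
\end{equation}

\step{Step 3. Freezing the polar.} Fix $(x,t)$. Set $z:=Z(x,t)$ and $f:=\rho(\cdot,t)(Z(\cdot,t)-z)$. The field $U(\cdot,t)=\rho(\cdot,t)z+f$ is $\A$-free, so for $\xi\in\Z^d\setminus\{0\}$,
\[
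\hat\rho(\xi,t)=-\frac{\Abb(\xi)z\cdot\Abb(\xi)\hat f(\xi)}{|\Abb(\xi)z|^2}.
\]
By~\eqref{eq:ell} this is a smooth $0$-homogeneous multiplier, with bounds uniform in $z\in\K\cap\{\ell=1\}$. Passing from $\rho(\cdot,t)$ to $t^n\nabla\partial_t^{n-1}\rho(\cdot,2t)$ multiplies it by $e^{-2\pi t|\xi|}$ and by an $n$-homogeneous function of $t\xi$. Hence~\eqref{eq:decay} gives
\[
|t^n\nabla\partial_t^{n-1}\rho(x,2t)|\lesssim\int_{\R^d}\int_0^1(1+|y|)^{-d-n+1}\rho(x+ty,t)\,t|\nabla Z|(x+sty,t)\dd s\dd y.
\]
By~\eqref{eq:harnack},
\[
\rho(x,2t)^{q/2-1}\rho(x+ty,t)\lesssim(1+|y|)^{2d+2}\rho(x+sty,t)^{q/2}.
\]
It follows that
\[
\rho(x,2t)^{q/2-1}|t^n\nabla\partial_t^{n-1}\rho(x,2t)|\lesssim\int_{\R^d}\int_0^1\frac{(t\rho^{q/2}|\nabla Z|)(x+sty,t)}{(1+|y|)^{d+1}}\dd s\dd y.
\]
Minkowski's inequality in $L^2(\mathrm dx\,\mathrm dt/t)$ and~\eqref{eq:hardy} now show that $X\le C_*Y$, with $C_*=C_*(\A,\K)$. Together with~\eqref{eq:X} and~\eqref{eq:Y} this gives $I\le\ell(\bar u)^q+6C_*(q-1)I$. So $I\le2\ell(\bar u)^q$ if $q-1\le1/(12C_*)$.
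\end{proof}

\section{Truncation inside a cone}\label{sec:trunc}

Throughout this section $\A$ has constant rank, $\K\ne\{0\}$ is a pointed closed convex cone, and \emph{$\K_\theta$ satisfies $(\mathrm{RH}_q)$ for some $\theta>0$ and $q>1$}. We prove the following.

\begin{proposition}\label{prop:CZ}
There is $q'>q$ such that $(\mathrm{CZ}_p)$ holds on $\K$ for all $1<p<q'$.
\end{proposition}

The main step is a local estimate whose constant does not depend on the truncation height $N$. Let $Q:=[-\frac12,\frac12]^d$.

\begin{lemma}\label{lem:trunc}
There is a constant $C_0$ such that for every $N\ge1$ there is $\delta\in(0,1)$ with the following property. Let $v\in C_c^\infty(\R^d;\K)$ satisfy $\fint_{B_r}|v|\le1$ for all $r\ge1$, and let $w:=v-\Pi(D)v$. Then
\[
\int_{Q\cap\{Mw\le\delta\}}\min\{|v|,N\}^q\dd x\le C_0.
\]
\end{lemma}

The field $\Pi(D)v$ is $\A$-free, but may leave the cone where $w$ is large. We mollify it there at a slowly varying scale, working with potentials. This idea goes back to M\"uller's sharp form~\cite{Muller} of Zhang's lemma~\cite{Zhang}; see~\cite{Gall} for potentials of order at most two. There is a further difficulty here. Positive kernels lack the vanishing moments that general potentials require, and the resulting error is too large where the averages of $|v|$ drop quickly from one scale to the next. At such points we retain a small part of the coarser average, which dominates the error.

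\begin{proof}
Let $u:=v-w$. We may assume that the closed set $G:=\{Mw\le\delta\}$ meets $Q$. Put $R(x):=\dist(x,G)$. Two small parameters $\kappa=2^{-m}$ and $\eps$ will be fixed in Step~3, independently of $N$ and $v$. We set $\tau:=N^{-q}$ and choose $\delta$ so that
\begin{equation}\label{eq:delta}
\delta^{-1/(d+1)}\ge1+\frac1{\eps\tau^2}.
\end{equation}
Implicit constants never depend on $N$, $\delta$, $v$ or the integer $J$ below. Until $\kappa$ and $\eps$ are fixed, any dependence on them is displayed.

Let $\rho(\cdot,t):=1+P_t*|v|$, and for $j\in\Z$ define
\[
v_j:=P_{2^{-j}}*v,\qquad\rho_j:=\rho(\cdot,2^{-j}),\qquad\eta_j:=P_{2^{-j}}*|w|.
\]
The hypotheses and~\eqref{eq:harnack} give
\begin{equation}\label{eq:growth}
\rho_0(x)+\eta_0(x)\lesssim(1+|x|)^{d+1},\qquad\eta_j(x)\le\delta\,(1+2^jR(x))^{d+1}.
\end{equation}
For $i\ge0$ let
\[
H_i:=\{\rho_i>2\rho_{i+m}\},\qquad E_i:=H_i\cup\{R\ge2^{-i}\}.
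\]
By uniform continuity of $v$, we can fix $J>m$ so large that $H_{J-m}=\emptyset$ and $|v_J-v|\le1$.

\step{Step 1. Weights.} For $j\ge0$ define
\begin{gather*}
\beta_j:=\min\bigl\{1,\tau(1+\eps2^jR)^{1/2}\bigr\},\qquad b_j:=\max_{0\le i\le j}2^{(i-j)/2}e^{-\eps2^i\dist(\cdot,E_i)},\\
a_j:=\max\{2^{-j/2},\beta_jb_j\}\le1,
\end{gather*}
where $e^{-\infty}=0$. The function $\log a_j$ is $2\eps2^j$-Lipschitz, and
\begin{equation}\label{eq:a}
a_{j+1}\ge2^{-1/2}a_j,\qquad a_j\ge\kappa^{1/2}a_{j+m}\ \text{ on }H_j,\qquad a_j=1\ \text{ on }\{\eta_j>1\}.
\end{equation}
The first property holds because $\beta_{j+1}\ge\beta_j$ and $b_{j+1}\ge2^{-1/2}b_j$. For the second, note that $b_j=1$ on $H_j$ and $\beta_j\ge\kappa^{1/2}\beta_{j+m}$. For the third, \eqref{eq:delta} and~\eqref{eq:growth} give $2^jR\ge1/(\eps\tau^2)$ on $\{\eta_j>1\}$, so $\beta_j=b_j=1$ there.

Mollify $a_j$ at scale $2^{-j}/\eps$ and multiply by a dimensional constant. This gives smooth functions $\tilde a_j$ with $(d+1)a_j\le\tilde a_j\lesssim a_j$ and $|\nabla^n\tilde a_j|\lesssim_n(\eps2^j)^na_j$. Put
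\[
\chi_j(x):=\exp\Bigl(-\sqrt{1+\eps^2|x|^2}-\sum_{0\le i<j}\tilde a_i(x)\Bigr),
\]
and let $\gamma_j:=\chi_j-\chi_{j+1}$ for $0\le j<J$ and $\gamma_J:=\chi_J$. Then $\sum_{j=0}^J\gamma_j=\chi_0$, and $\gamma_j\approx\chi_ja_j$ for $j<J$.

Let $n\ge1$. By~\eqref{eq:a}, $1+\sum_{i\le j}2^{in}a_i\lesssim2^{jn}a_j$. So the derivatives of order $n$ of $\log\chi_{j+1}$ are $O((\eps2^j)^na_j)$. Since $a_j\le1$, the chain rule gives
\begin{equation}\label{eq:chi}
|\nabla^n\chi_{j+1}|\lesssim_n\eps2^{jn}\gamma_j\qquad(n\ge1,\ 0\le j<J).
\end{equation}

\step{Step 2. An $\A$-free field.} Fix a radial $S\in C_c^\infty(B_1)$ equal to $1$ near $0$, and set
\[
\Phi(\xi):=e^{-2\pi|\xi|}+S(\xi/\kappa)(1-e^{-2\pi|\xi|}),\qquad\Phi_j:=\Phi(2^{-j}D).
\]
The function $\Phi$ is Schwartz and equals $1$ near the origin. The symbols $\kappa^{-1}S(\xi)(1-e^{-2\pi\kappa|\xi|})$ satisfy~\eqref{eq:decay} with $n=1$, uniformly in $\kappa$. Hence
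\[
|\Phi_ju-P_{2^{-j}}*u|\lesssim\kappa P_{2^{m-j}}*|u|.
\]
Since $\kappa\eta_{j-m}\le\eta_j$ by~\eqref{eq:harnack}, we obtain
\begin{equation}\label{eq:Phi}
|\Phi_ju-v_j|\lesssim\kappa\rho_{j-m}+\eta_j.
\end{equation}

Define $\psi_j$ by $\hat\psi_j(\xi):=(2\pi\mathrm i)^{-l}g_0(\xi)^{-1}(\Phi(2^{-j-1}\xi)-\Phi(2^{-j}\xi))\hat u(\xi)$. The multiplier is Schwartz because the difference vanishes near $0$. As $\Pi\hat u=\hat u$, we have
\begin{equation}\label{eq:psi}
\B\psi_j=\Phi_{j+1}u-\Phi_ju,\qquad|\nabla^n\psi_j|\lesssim_{\kappa,n}2^{j(n-l)}(\rho_j+\eta_j).
\end{equation}
The field $h:=\sum_{j=0}^{J-1}\B(\chi_{j+1}\psi_j)$ is $\A$-free, has integral zero, and decays exponentially with all its derivatives. Summation by parts gives
\[
h=\sum_{j=0}^J\gamma_j\Phi_ju-\chi_0\Phi_0u+\sum_{j=0}^{J-1}[\B,\chi_{j+1}]\psi_j.
\]
We compare $h$ with $z:=\sum_{j=0}^J\gamma_jv_j$, which takes values in $\K$. By~\eqref{eq:chi}--\eqref{eq:psi} and $\kappa\rho_{-m}\le\rho_0$,
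\begin{equation}\label{eq:err}
|h-z|\lesssim\kappa\sum_j\gamma_j\rho_{j-m}+\sum_j\gamma_j\eta_j+\chi_0(\rho_0+\eta_0)+C_\kappa\eps\sum_j\gamma_j(\rho_j+\eta_j).
\end{equation}

\step{Step 3. The errors.} Fix $x$ and consider the first sum in~\eqref{eq:err}. If $j<m$, then $\kappa\rho_{j-m}\le\rho_0$ by~\eqref{eq:harnack}. If $j\ge m$ and $x\notin H_{j-m}$, then $\rho_{j-m}\le2\rho_j$. If $j\ge m$ and $x\in H_{j-m}$, then $j<J$, and~\eqref{eq:a} gives
\[
\gamma_j\lesssim\chi_ja_j\le\kappa^{-1/2}\chi_{j-m}a_{j-m}\lesssim\kappa^{-1/2}\gamma_{j-m}.
\]
Altogether,
\[
\kappa\sum_j\gamma_j\rho_{j-m}\lesssim\chi_0\rho_0+\kappa^{1/2}\sum_j\gamma_j\rho_j.
\]

In the second sum, the indices with $\eta_j\le1$ contribute at most $\chi_0$. If $\eta_j>1$, then $a_j=1$, so
\[
\chi_{j+1}\eta_{j+1}\le e^{-d-1}2^d\chi_j\eta_j\le\tfrac12\chi_j\eta_j.
\]
A maximal run of such indices starting at $j_0$ thus contributes at most $2\chi_{j_0}\eta_{j_0}$. Here $\chi_{j_0}\lesssim\gamma_{j_0}$, and $\eta_{j_0}\le2^d\eta_{j_0-1}\le2^d$ unless $j_0=0$. Hence $\sum_j\gamma_j\eta_j\lesssim\chi_0(1+\eta_0)$.

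Finally, $\sum_j\gamma_j\rho_j\le\chi_0+\ell(z)$ because $|v|\le\ell(v)$. We now fix first $\kappa$ and then $\eps$ so small that~\eqref{eq:err} and~\eqref{eq:growth} give
\begin{equation}\label{eq:err2}
|h-z|\le\theta\ell(z)+Ce^{-\eps|x|}(1+|x|)^{d+1}.
\end{equation}

\step{Step 4. Periodization.} Let $h^\circ$ and $z^\circ$ be the sums of all integer translates of $h$ and $z$. Then $z^\circ$ is $\K$-valued, and $|h^\circ-z^\circ|\le\theta(\ell(z^\circ)+C_1)$ for a constant $C_1$, by~\eqref{eq:err2}. Consequently $\tilde u:=h^\circ+C_1e$ is a smooth periodic $\A$-free field with values in $\K_\theta$ and mean $C_1e$. Since $\theta|\ell|\le\frac12$, it satisfies $\ell(\tilde u)\ge\frac12\ell(z^\circ)\ge\frac12\chi_J|v_J|$. Thus $(\mathrm{RH}_q)$ gives
\begin{equation}\label{eq:survive}
\int_Q(\chi_J|v_J|)^q\dd x\lesssim1.
\end{equation}

\step{Step 5. The weight $\chi_J$ is bounded below on most of $G\cap Q$.} We claim that
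\begin{equation}\label{eq:b}
\int_{G\cap Q}\sum_{j\ge0}b_j\dd x\lesssim1.
\end{equation}
Let $H_i':=\{\rho_i>\frac32\rho_{i+m}\}$ and $O_i:=\{R\ge2^{-i-1}\}$. By~\eqref{eq:harnack}, the set $H_i'\cup O_i$ contains the $c2^{-i}$-neighborhood of $E_i$, for some $c=c(d,\kappa)>0$. Therefore
\[
\sum_jb_j\le4\sum_{i\ge0}e^{-\eps2^i\dist(\cdot,E_i)}\lesssim\sum_{i\ge0}P_{2^{-i}}*(\mathbf 1_{H_i'}+\mathbf 1_{O_i}).
\]

If $y\in H_i'$, the Cauchy--Schwarz inequality gives $\int_{\kappa2^{-i}}^{2^{-i}}t|\partial_t\log\rho(y,t)|^2\dd t\gtrsim1$. Also, $\int_QP_{2^{-i}}(x-y)\dd x\lesssim(1+|y|)^{-d-1}$. So the sets $H_i'$ contribute to~\eqref{eq:b} at most a constant times
\[
\int_{\R^d}\int_0^1\frac{t\,|\nabla_{y,t}\log\rho|^2}{(1+|y|)^{d+1}}\dd t\dd y\lesssim\log\rho(0,2)\lesssim1.
\]
Indeed, $\log\rho\ge0$ is superharmonic on the upper half-space, with $-\Delta\log\rho=|\nabla\log\rho|^2$. It thus dominates the Green potential of $|\nabla\log\rho|^2$. The Green function with pole $(0,2)$ is at least $c\,t(1+|y|)^{-d-1}$ for $t\le1$.

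For $x\in G$ and $y\notin G$ we have $|x-y|\ge R(y)$ and
\[
\sum_{i\ge0}P_{2^{-i}}(x-y)\mathbf 1_{O_i}(y)\lesssim\frac{\min\{1,R(y)\}}{|x-y|^{d+1}}.
\]
The integral of the right-hand side over $x\in G\cap Q$ is $O((1+|y|)^{-d-1})$. Integrating in $y$ completes the proof of~\eqref{eq:b}.

On $G$ we have $\beta_j=\tau$, so $\sum_ja_j\le4+\tau\sum_jb_j$. By~\eqref{eq:b}, $\chi_J\gtrsim1$ on $G\cap Q$ outside a set of measure $O(\tau)$. With~\eqref{eq:survive} and $|v_J-v|\le1$ we conclude that
\[
\int_{G\cap Q}\min\{|v|,N\}^q\dd x\lesssim1+\tau N^q=2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:CZ}]
We use a level-set argument in the spirit of~\cite{Gehring,CP}. Let $v\in C_c^\infty(\R^d;\K)$, $w:=v-\Pi(D)v$ and $\lambda>0$. Take a Whitney cube of the open set $\{Mv>\lambda\}$. The averages of $|v|$ on concentric balls with radius at least its side length are at most $C_d\lambda$, where $C_d\ge1$. Rescale the cube to $Q$, apply Lemma~\ref{lem:trunc} to $v/(C_d\lambda)$, and sum over the cubes:
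\[
\int_{\{\lambda<|v|\le N\lambda,\ Mw\le\delta\lambda\}}|v|^q\dd x\le C_0C_d^q\,\lambda^q\,|\{Mv>\lambda\}|.
\]
Multiply by $\lambda^{p-q-1}$ and integrate in $\lambda$. A point of $E:=\{NMw\le\delta|v|\}$ belongs to the domain of integration whenever $|v|/N\le\lambda<|v|$. By the maximal theorem,
\[
\int_{1/N}^1s^{p-q-1}\dd s\int_E|v|^p\dd x\le C_p\|v\|_{L^p}^p,
\]
where $C_p$ is independent of $N$ and locally bounded in $p\in(1,\infty)$.

As $N\to\infty$, the first factor tends to $\infty$ if $p\le q$, and to $1/(p-q)$ if $p>q$. So there is $q'>q$ such that, for each $p\in(1,q')$, this factor exceeds $2C_p$ for some $N$. Then
\[
\|v\|_{L^p}^p\le\tfrac12\|v\|_{L^p}^p+(N/\delta)^p\|Mw\|_{L^p}^p,
\]
and~\eqref{eq:proj} finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I(\A,\K)$ be the set of $p\in(1,\infty)$ for which $(\mathrm{CZ}_p)$ holds. By Lemma~\ref{lem:loc}, it suffices to show that $I(\A,\K)=(1,q_*)$ with $q_*>1$. The last assertion then follows because measures belong locally to $W^{-k,p}$ for $p<1^{*k}$. The case $\K=\{0\}$ is trivial.

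\step{Step 1. Constant rank, pointed cone.} Proposition~\ref{prop:RH}, applied to $\K_\theta$, and Proposition~\ref{prop:CZ} show that $I(\A,\K)\neq\emptyset$. If $q\in I(\A,\K)$, then Lemma~\ref{lem:loc} and Proposition~\ref{prop:CZ} give $(1,q')\subset I(\A,\K)$ for some $q'>q$. This proves the claim.

\step{Step 2. Any operator, pointed cone.} Introduce $W$-valued unknowns $f=(f_\alpha)_{|\alpha|=k}$ and set
\[
\tilde\A(v,f):=\A v+\sum_{|\alpha|=k}\partial^\alpha f_\alpha.
\]
The symbol of $\tilde\A$ is onto for every $\xi\neq0$, so $\tilde\A$ has constant rank. The cone $\K\times\{0\}$ meets $\Lambda_{\tilde\A}$ only at the origin, and $I(\A,\K)=I(\tilde\A,\K\times\{0\})$. So Step~1 applies.

\step{Step 3. Any cone.} Write $\K=L+\K_0$, where $L:=\K\cap(-\K)$ and $\K_0:=\K\cap L^\perp$. The cone $\K_0$ is pointed. By~\eqref{eq:ell}, $E(\xi):=\Abb(\xi)|_L$ is injective for $\xi\ne0$. Let $\Gamma(\xi)$ be the orthogonal projection onto $(\im E(\xi))^\perp$. Then $\det(E^*E)\,\Gamma\Abb|_{L^\perp}$ is a homogeneous polynomial. It is the symbol of an operator $\A'$ on $L^\perp$, whose multiplier we denote by $T'$.

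If $z\in\K_0\cap\Lambda_{\A'}$, then $z+y\in\K\cap\Lambda_\A$ for some $y\in L$, so $z=0$. Thus Step~2 applies to $(\A',\K_0)$.

Let $S$ be the multiplier with symbol $E^\dagger\Abb|_{L^\perp}$. Split $v=v_L+v_0\in L^p$ according to $V=L\oplus L^\perp$. The orthogonal decomposition $\Abb\hat v=E(\hat v_L+\widehat{Sv_0})+\Gamma\Abb\hat v_0$ and Mihlin's theorem give
\[
\|Tv\|_{L^p}\approx\|v_L+Sv_0\|_{L^p}+\|T'v_0\|_{L^p}.
\]
Since $S$ is bounded on $L^p$, this shows $I(\A',\K_0)\subset I(\A,\K)$. The choice $v_L=-Sv_0$ gives the reverse inclusion, because $(\mathrm{CZ}_p)$ extends to $L^p(\R^d;\K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $q:=d/(d-k)$. Suppose that $\A\mu=e\delta_0$ and $\mu\in L^q$ near $0$. Testing with a cut-off function at scale $r$ gives
\begin{equation}\label{eq:point}
|e|\lesssim r^{-k}|\mu|(B_r)\lesssim\|\mu\|_{L^q(B_r)}\to0\qquad\text{as }r\to0.
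\end{equation}
So~\eqref{eq:NC} is necessary.

Next we check the two criteria for~\eqref{eq:NC}. Let $\A$ be canceling and of constant rank. Apply to $\A\mu=e\delta_0$ an operator whose symbol has kernel $\im\Abb(\xi)$. This gives $e\in\im\Abb(\xi)$ for all $\xi\ne0$, so $e=0$. Now let $k$ be odd and $\K$ pointed, and let $\mu^-$ be the image of $\mu$ under $x\mapsto-x$. Then $\mu+\mu^-$ is $\K$-valued and $\A$-free, hence locally in $L^q$ by Theorem~\ref{thm:main}. As $|\mu|\le\ell(\mu+\mu^-)$, \eqref{eq:point} gives $e=0$.

It remains to prove sufficiency, so assume~\eqref{eq:NC}. Let $v$ be smooth and $\K$-valued on $\overline{B_8}$. Put $\sigma:=\A v$ and $\dd\nu:=\mathbf 1_{B_8}|\sigma|\dd x$, and let $\|\nu\|$ be the mass of $\nu$. We will show that for every $\theta>0$,
\begin{equation}\label{eq:goal}
\|\sigma\|_{W^{-k,q}(B_2)}\lesssim\theta\|v\|_{L^q(B_8)}+C_\theta\|\nu\|.
\end{equation}
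Inserting this in Theorem~\ref{thm:main}(iii) on $B_1\Subset B_2$ and rescaling, we obtain the hypothesis of Lemma~\ref{lem:abs}. Mollification then yields~\eqref{eq:main}.

As in~\cite{Stol}, we separate the scales at which $\nu$ resembles a point mass from the others. For a ball or cube $E$ set
\[
\omega(E):=\inf_{y\in\R^d}\int_E\Bigl(\frac{|y-y'|}{\diam E}\Bigr)^{1/2}\dd\nu(y').
\]
Call a scalar function $\phi$ \emph{adapted} to $B_s(x)$ if it vanishes outside this ball and $|\phi(y)-\phi(y')|\le(|y-y'|/s)^{1/2}$ for all $y,y'$.

\step{Step 1.} If $B_{2s}(x)\subset B_8$ and $\phi$ is adapted to $B_s(x)$, then
\begin{equation}\label{eq:comp}
s^{k-d}\Bigl|\int\phi\sigma\Bigr|\le\theta\fint_{B_{2s}(x)}|v|+C_\theta s^{k-d}\omega(B_{2s}(x)).
\end{equation}
By scaling we may take $x=0$ and $s=1$. If~\eqref{eq:comp} fails, there are $\K$-valued $v_n$ bounded in $L^1(B_2)$, adapted functions $\phi_n$ and points $y_n$ such that $\sigma_n:=\A v_n$ satisfies
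\[
\Bigl|\int\phi_n\sigma_n\Bigr|=1,\qquad\int_{B_2}|y_n-y'|^{1/2}|\sigma_n(y')|\dd y'\to0.
\]
Let $e_n:=\int_{B_2}\sigma_n$. Then $\int_{B_2}\phi\sigma_n-\phi(y_n)e_n\to0$, uniformly over $\phi$ with bounded $C^{1/2}$ seminorm. Taking $\phi=\phi_n$ shows that $y_n\in B_1$ for large $n$ and that $\liminf|e_n|\ge1$. Taking $\phi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$ and using the equation shows that $(e_n)$ is bounded. A weak* limit point of $(v_n)$ is then a $\K$-valued measure with $\A\mu=e\delta_y$ in $B_2$, where $|y|\le1$ and $e\neq0$. This contradicts~\eqref{eq:NC}.

\step{Step 2.} Let $G_k$ be the Bessel kernel of order $k$. It satisfies $|\nabla^nG_k(y)|\lesssim|y|^{k-d-n}e^{-|y|/2}$. Let $\zeta\in C_c^\infty(B_3;[0,1])$ equal $1$ on $B_2$, and put $F:=G_k*(\zeta\sigma)$. By the Fefferman--Stein inequality,
\[
\|\sigma\|_{W^{-k,q}(B_2)}\lesssim\|F\|_{L^q}\lesssim\|F^\#\|_{L^q},
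\]
where $F^\#(x)$ is the supremum over $t>0$ of the mean oscillation of $F$ on $B_t(x)$. We claim that
\begin{equation}\label{eq:sharp}
F^\#(x)\lesssim\theta M(\mathbf 1_{B_8}v)(x)+C_\theta\sup_{s>0}s^{k-d}\omega(B_s(x))+\|\nu\|(1+|x|)^{-d}.
\end{equation}

If $t\ge1$ or $|x|\ge5$, the average of $|F|$ on $B_t(x)$ is bounded by the last term. Otherwise we must estimate $\int fF=\int\zeta(G_k*f)\sigma$, where $f$ is supported in $B_t(x)$, has mean zero, and satisfies $|f|\le t^{-d}$. The function $G_k*f$ is $O(t^{k-d})$, with $C^{1/2}$ seminorm $O(t^{k-d-1/2})$. For $|y-x|\ge2t$ and $n=0,1$, the mean-zero condition gives $|\nabla^n(G_k*f)(y)|\lesssim t|y-x|^{k-d-1-n}$. A dyadic partition of unity around $x$ therefore yields
\[
\zeta\,(G_k*f)=C\sum_{i\ge0}2^{-i}s_i^{k-d}\phi_i,\qquad s_i:=2^{i+2}t,
\]
with $\phi_i$ adapted to $B_{s_i}(x)$. Apply~\eqref{eq:comp} to the terms with $s_i\le1$. The others contribute $O(\|\nu\|)$. This proves~\eqref{eq:sharp}.

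\step{Step 3.} Every ball lies in a cube of comparable size from one of finitely many dyadic grids. Since $(d-k)q=d$, the $q$-th power of the $L^q$ norm of the supremum in~\eqref{eq:sharp} is at most $C\sum_Q\omega(Q)^q$, summed over the cubes of these grids.

Fix one grid, and discard the cubes with $\nu(Q)=0$. Using $\omega(Q)\le\nu(Q)$ and averaging the point $y$ with respect to $\nu$, we get
\[
\omega(Q)^q\le\nu(Q)^{q-2}\iint_{Q\times Q}\Bigl(\frac{|y-y'|}{\diam Q}\Bigr)^{1/2}\dd\nu(y')\dd\nu(y).
\]
For fixed $y\ne y'$, the integrand sums to at most $4$ over the cubes containing both points. If $q\ge2$, this gives $\sum_Q\omega(Q)^q\le4\|\nu\|^q$.

If $q<2$, we use $\nu(Q)^{q-2}\le\nu(Q_{y,y'})^{q-2}$, where $Q_{y,y'}$ is the smallest cube containing $y$ and $y'$. Let $m_i$ be the $\nu$-mass of the cube of side $2^{-i}$ containing $y$. For $\nu$-almost every $y$, integrating over those $y'$ for which $Q_{y,y'}$ exists,
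\[
\int\nu(Q_{y,y'})^{q-2}\dd\nu(y')=\sum_im_i^{q-2}(m_i-m_{i+1})\le\int_0^{\|\nu\|}s^{q-2}\dd s.
\]
Again $\sum_Q\omega(Q)^q\lesssim\|\nu\|^q$. Taking $L^q$ norms in~\eqref{eq:sharp} now gives~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Since $0\notin\U$, there is a linear form $\ell$ that is positive on $\U$. It is comparable to the norm on each subcone. Fix $e\in\U$. The implications (b)$\Rightarrow$(a) and (c)$\Rightarrow$(d) are trivial.

\step{\textup{(b)}$\Rightarrow$\textup{(c)}.} Increasing $q$ slightly, we may assume $q>1$. For $v\in C_c^\infty(B_1;\K)$ we have $\alpha!\,A_\alpha\int v=(-1)^k\int x^\alpha\A v$. Since $\int v\in\K$, condition~\eqref{eq:ell} gives $\|v\|_{L^1}\lesssim|\int v|\lesssim\|\A v\|_{L^1}$. Now use Theorem~\ref{thm:main}(iii) and the embedding $L^p(B_2)\subset W^{-k,q}(B_2)$.

\step{\textup{(d)}$\Rightarrow$\textup{(e)}.} Let $u=\bar u+\B\psi\not\equiv0$ be a smooth periodic $\A$-free field with values in a subcone $\K$. Fix $\zeta_0,\zeta_1\in C_c^\infty(B_1;[0,1])$ with $0\not\equiv\zeta_1\le\frac12$ and $\zeta_0=1$ on $\supp\zeta_1$. Put
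\[
v_n:=\zeta_0\bar u+n^{-l}\B(\zeta_1\psi(n\,\cdot)).
\]
On $\supp\zeta_1$ we have $v_n=(1-\zeta_1)\bar u+\zeta_1u(n\,\cdot)+O(1/n)$, and elsewhere $v_n=\zeta_0\bar u$. So $v_n$ takes values in a fixed subcone $\K_\theta$ when $n$ is large. Since $\A v_n=\A(\zeta_0\bar u)$, statement (d) gives $\|u\|_{L^q(\T^d)}\lesssim\liminf_n\|v_n\|_{L^q}\lesssim|\bar u|$.

\step{\textup{(e)}$\Rightarrow$\textup{(b)}.} For $q=1$ this is Theorem~\ref{thm:main}. For $q>1$, apply (e) to $\K_\theta$ and use Proposition~\ref{prop:CZ}.

\step{\textup{(f)}$\Rightarrow$\textup{(e)}.} On a subcone, $F(z)\approx|z|^q$ for $z\neq0$. Apply quasiconcavity to $u+se$ and let $s\downarrow0$.

\step{\textup{(a)}$\Rightarrow$\textup{(f)}.} If $q=1$, take $F=\ell$. Otherwise choose exponents $1<r_n<q$ with $r_n\to q$, and increasing subcones $\K_n$ whose interiors contain $e$ and exhaust $\U$. For $z\in\inter\K_n$ let
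\[
F_n(z):=\sup\Bigl\{\int_{\T^d}\ell(u)^{r_n}:u\in C^\infty(\T^d;\inter\K_n),\ \A u=0,\ \bar u=z\Bigr\}.
\]
This is finite because $r_n<q_*(\A,\K_n)$. It is also positive and $r_n$-homogeneous, and $F_n(z+y)\ge F_n(z)$ for $y\in\K_n$.

Let $S\subset\inter\K_{n_0}$ be compact. There is a constant $C_S$ such that $(1+C_S|z-z'|)z-z'\in\K_n$ for all $z,z'\in S$ and $n\ge n_0$. Hence
\[
F_n(z')\le(1+C_S|z-z'|)^qF_n(z).
\]
So each $F_n$ is continuous, and a subsequence of $F_n/F_n(e)$ converges locally uniformly on $\U$ to a positive $q$-homogeneous function $F$.

It remains to check that each $F_n$ is $\A$-quasiconcave on $\inter\K_n$. Let $u\in C^\infty(\T^d;\inter\K_n)$ be $\A$-free and let $0<s<1$. Divide $\T^d$ into cubes $Q_i$ with centers $x_i$, and put $z_i:=s\,u(x_i)$. If the cubes are small, then $u-z_i\in\inter\K_n$ on $\overline{Q_i}$. Take competitors $u_i=z_i+\B\psi_i$ for $F_n(z_i)$ and cut-off functions $\zeta_i\in C_c^\infty(\inter Q_i;[0,1])$. For integers $j\ge1$, the field $u+j^{-l}\sum_i\B(\zeta_i\psi_i(j\,\cdot))$ is $\A$-free with mean $\bar u$. On $Q_i$ it equals
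\[
(u-z_i)+(1-\zeta_i)z_i+\zeta_iu_i(j\,\cdot)+O(1/j).
\]
So it is a competitor for $F_n(\bar u)$ when $j$ is large. Letting $j\to\infty$, we find
\[
F_n(\bar u)\ge\sum_i\int\zeta_i^{r_n}\dd x\int_{\T^d}\ell(u_i)^{r_n}\dd x.
\]
Optimizing in $\zeta_i$ and $u_i$ gives $F_n(\bar u)\ge\sum_i|Q_i|F_n(z_i)$. Refining the cubes and letting $s\uparrow1$, we obtain $F_n(\bar u)\ge\int_{\T^d}F_n(u)$.
\end{proof}

\section{Counterexamples}\label{sec:ex}

\begin{example}[Conjecture~\ref{conj} needs constant rank]\label{ex:rank}
Let $d=3$ and write $x=(x',x_3)$. Let $V$ be the space of symmetric $2\times2$ matrices, and set $\A v:=(\operatorname{Div}_{x'}v,\partial_3v)$. The wave cone consists of the singular matrices, so we may take for $\U$ the positive definite ones. Every $v\in C_c^\infty(B_1;V)$ satisfies $\|v\|_{L^\infty}\le2\|\partial_3v\|_{L^\infty}$. The conjecture would therefore force $q_{\max}=\infty$. It would then predict~\eqref{eq:GRS} on every subcone with $p=2$ and $q=3<2^{*1}=6$.

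Consider $w(x'):=\operatorname{cof}\nabla^2|x'|^{5/4}$. This field is divergence-free, with eigenvalues $\frac54|x'|^{-3/4}$ and $\frac5{16}|x'|^{-3/4}$. It takes values in the subcone $\{0\le\lambda_{\max}\le4\lambda_{\min}\}$, and it lies in $L^2_{\mathrm{loc}}$ but not in $L^3_{\mathrm{loc}}$. Let $w_s$ be its mollifications, and let $\zeta\in C_c^\infty(B_1;[0,1])$ equal $1$ near $0$. The fields $v_s:=\zeta(x)w_s(x')$ have values in the same subcone. As $s\to0$, $\|\A v_s\|_{L^2}$ stays bounded while $\|v_s\|_{L^3}\to\infty$.
\end{example}

\begin{example}[Concavity along the wave cone is not enough]\label{ex:sverak}
We adapt \v Sver\'ak's three-wave construction~\cite{Sverak}. Let $d=2$, $V=\R^3$, $\U=(0,\infty)^3$, and
\[
\A u:=\partial_1^2(\partial_1-\partial_2)^2u_1+\partial_2^2(\partial_1-\partial_2)^2u_2+\partial_1^2\partial_2^2u_3.
\]
The three entries of $\Abb(\xi)$ are non-negative and have no common zero $\xi\ne0$. So $\A$ has constant rank and $\U\cap\Lambda_\A=\emptyset$. The kernels at $\xi=(1,0)$, $(0,1)$, $(1,1)$ are the planes $\{z_1=0\}$, $\{z_2=0\}$, $\{z_3=0\}$.

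The function $F_0(z):=(z_1z_2z_3)^{1/2}$ is $\frac32$-homogeneous and concave along $\Lambda_\A$. Indeed, its second derivative in a direction $h\in\Lambda_\A$ is $\frac14F_0\,[(\sum y_i)^2-2\sum y_i^2]$, with $y_i=h_i/z_i$. This is non-positive because the $y_i$ do not all have the same strict sign.

Nevertheless $q_{\max}<\frac32$. Otherwise Theorem~\ref{thm:opt} provides a positive $\frac32$-homogeneous $\A$-quasiconcave function $F$. Testing with one-dimensional fields shows that $F$ is concave along the three coordinate planes. So $t\mapsto F(tz_1,tz_2,z_3)$ is positive and concave on $(0,\infty)$. Hence $F/F_0$ does not increase when two coordinates are multiplied by the same $t\ge1$. The composition of the three operations of this kind is $z\mapsto t^2z$, which leaves $F/F_0$ unchanged. Thus each of them leaves $F/F_0$ unchanged, and $F$ is a multiple of $F_0$.

But $F_0$ is not $\A$-quasiconcave. With $a=\cos2\pi x_1$, $b=\cos2\pi x_2$ and $c=\cos2\pi(x_1+x_2)$, the field
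\[
u:=(1,1,1)-s\,(b+c,\,a+c,\,a+b)
\]
is $\A$-free. A Taylor expansion gives, for small $s>0$,
\[
\int_{\T^2}F_0(u)=1+\frac{s^3}2\int_{\T^2}abc+O(s^4)=1+\frac{s^3}8+O(s^4)>F_0(\bar u).
\]
\end{example}

\end{document}
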